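\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bim}{\operatorname{Bim}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Primitive groups on compact K\"ahler manifolds]
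{Null-entropy normal subgroups of primitive groups on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group of automorphisms of a compact K\"ahler manifold $X$ and $N$ a normal subgroup of null entropy. Dinh, Hu and Zhang showed that if $G$ is solvable of maximal dynamical rank, then $N$ is finite or $X$ is a complex torus. We prove this dichotomy, with no condition of rank or solvability, whenever $G$ has an element of positive entropy and preserves no non-trivial meromorphic fibration. For such a group of bimeromorphic maps, either $N$ is locally finite, or $G$ is conjugate to an affine group of a complex torus or of $(\bC^*)^n$. We also obtain a Berger--Wang formula for dynamical degrees, and show that every finitely generated torsion group of bimeromorphic maps is finite.
\end{abstract}

\maketitle

\section{Introduction}

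Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\ge1$, and $\omega$ is a K\"ahler class with $\omega^n=1$. We write $\Bim(X)$ for the group of bimeromorphic self-maps, $\Aut(X)$ for the automorphism group and $\Aut_0(X)$ for its identity component. The \emph{degree} and the \emph{first dynamical degree} of $g\in\Bim(X)$ are
$$\deg g:=g^*\omega\cdot\omega^{n-1},\qquad d_1(g):=\lim_{k\to\infty}(\deg g^k)^{1/k}.$$
We say that $g$ has \emph{null entropy} if $d_1(g)=1$, and \emph{positive entropy} otherwise. For automorphisms this agrees with the topological notion, by the theorems of Gromov and Yomdin. A group has null entropy if all its elements do. It is \emph{bounded} if the degrees of its elements are bounded. These notions depend neither on $\omega$ nor on the bimeromorphic model of $X$.

For $G\le\Aut(X)$, let $N(G)$ be the set of its null-entropy elements. If $G$ is solvable, then after passing to a subgroup of finite index, $N(G)$ is a normal subgroup and $G/N(G)\cong\bZ^r$ with $r\le n-1$ \cite{Zh}. The integer $r$ is the \emph{dynamical rank}. The extremal case is the subject of the following theorem.

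\begin{theorem}[Dinh--Hu--Zhang {\cite[Theorem 1.2]{DHZ}}]\label{DHZ}
Let $n\ge2$ and $G\le\Aut(X)$. If $N(G)$ is a subgroup and $G/N(G)\cong\bZ^{n-1}$, then $N(G)$ is finite or $X$ is a complex torus.
\end{theorem}

The proof in \cite{DHZ} uses the value $n-1$ to construct a big class fixed by $N(G)$. We show that one geometric consequence of the rank hypothesis is enough.

A \emph{fibration} is a dominant meromorphic map $X\dashrightarrow Y$ to a compact K\"ahler manifold, with irreducible general fibre. It is \emph{$G$-equivariant} if the action of $G$ descends to a bimeromorphic action on $Y$. The group $G$ is \emph{primitive} if there is no such fibration with $0<\dim Y<n$. We impose nothing on subgroups of finite index.

\begin{theorem}\label{ThA}
Let $G\le\Aut(X)$ be a primitive group containing an element of positive entropy, and let $N$ be a normal subgroup of null entropy. Then either $N$ is finite, or $X$ is a complex torus and a finite-index subgroup of $N$ consists of translations.
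\end{theorem}

\begin{remark}
(1) Theorem \ref{ThA} contains Theorem \ref{DHZ}. Indeed, a group of automorphisms acts biholomorphically on a K\"ahler model of the base of any equivariant fibration: resolve equivariantly the image of the base in the cycle space. If $0<\dim Y<n$, this forces $r\le n-2$ by \cite[Lemma 2.10]{Zh}.

(2) Primitivity cannot be omitted, as products with $\bP^1$ show. It already occurs for cyclic groups, on rational and Calabi--Yau manifolds of every even dimension \cite{Og}.

(3) If $X$ is not a torus, a primitive solvable group of any dynamical rank $r\ge1$ is therefore virtually isomorphic to $\bZ^r$. So, outside tori, part (1) of \cite[Problem 1.7]{DHZ} reduces to its part (2).
\end{remark}

The maps need not be holomorphic. One new model then appears, coming from the primitive group $\mathrm{GL}_n(\bZ)\ltimes(\bC^*)^n$. An automorphism of a complex torus or of $(\bC^*)^n$ is \emph{affine} if it is a group automorphism followed by a translation.

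\begin{theorem}\label{ThB}
Let $G\le\Bim(X)$ be a primitive group containing an element of positive entropy, and let $N$ be a normal subgroup of null entropy. Then either every finitely generated subgroup of $N$ is finite, or $G$ is bimeromorphically conjugate to a group of affine automorphisms of a compact complex torus or of $(\bC^*)^n$.
\end{theorem}

Both theorems come from the next one, in which the group is not assumed to be solvable or amenable.

\begin{theorem}\label{ThC}
Let $\Gamma\le\Bim(X)$ be a finitely generated group of null entropy. Then there is a $\Gamma$-equivariant fibration $X\dashrightarrow Y$ with $\dim Y>0$ such that the image of $\Gamma$ in $\Bim(Y)$ is bounded.
\end{theorem}

This settles Burnside's problem for $\Bim(X)$, and in particular for the complex Cremona groups of all dimensions.

\begin{corollary}\label{Burnside}
Every finitely generated torsion subgroup of $\Bim(X)$ is finite.
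\end{corollary}

The closest earlier results known to us are the following. Fu and Zhang \cite{FZ} characterized tori among primitive pairs for which $G\cap\Aut_0(X)$ is infinite. The group structure of null-entropy subgroups of $\Aut(X)$ is studied in \cite{DLOZ}. On surfaces, Theorem \ref{ThC} goes back to Gizatullin and Diller--Favre for one map \cite{Gi,DF}, and to Cantat \cite{Can} for groups, as does Corollary \ref{Burnside}. For a single automorphism in higher dimension, the existence of an invariant fibration was asked in \cite[Question 3]{LB}.

We leave two questions unanswered.

\begin{problem}
{\rm(1)} In the first case of Theorem \ref{ThB}, is $N$ finite unless the second case holds? {\rm(2)} Describe the primitive actions of $\bZ^r$ for $2\le r<n-1$.
\end{problem}

Section \ref{s2} shows that degrees grow subexponentially in a null-entropy group. Section \ref{s3} contains a zero estimate along orbits. In Section \ref{s4} we construct almost invariant K\"ahler classes and an auxiliary current. The results above are proved in Section \ref{s5}. The preprints \cite{Ou,CaoP} are needed only for non-projective manifolds.

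\medskip\noindent
{\bf Outline of the proof.} In Theorem \ref{ThC} we may take $\Gamma$ primitive. For each ball of $\Gamma$ we find a K\"ahler class of volume one, on some model of $X$, which the ball distorts by a bounded factor. Its Seshadri constants and the size of the cotangent bundle are also controlled, uniformly in the radius. Consequently, a current on $X\times X$ with poles at $k$ points $(x_a,gx_a)$ has a pole along the whole graph of $g$, where $k$ is independent of the radius. Letting the images of the $x_a$ vary, we get a current on $X^{k+1}$ with poles of a fixed size along an arbitrarily large piece of an orbit. The zero estimate turns this into an equivariant fibration of $X^{k+1}$, from which we bound the degrees.

The vanishing argument is a form of the polynomial method, compare \cite{GK}. Slope estimates along the diagonal also occur in \cite{Ou,CaoP} and in the work on non-vanishing surveyed in \cite{Jet}. Other borrowed ideas are credited where they are used.

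\section{Berger and Wang type theorem}\label{s2}

A \emph{model} of $X$ is a compact K\"ahler manifold with a bimeromorphic morphism to $X$. For real $(1,1)$-classes, $\alpha\le\beta$ means that $\beta-\alpha$ is pseudo-effective. Classes on different models are compared and multiplied after pull-back to a common model. If $\alpha$ is nef and $\beta$ is nef and big, Siu's inequality, in the form due to Popovici \cite{Po}, reads
\begin{equation}\label{Siu}
\alpha\le n\,\frac{\alpha\cdot\beta^{n-1}}{\beta^n}\,\beta .
\end{equation}

For $g\in\Bim(X)$, choose a model $\mu:X'\to X$ such that $g\mu$ is holomorphic. Put $\omega_g:=(g\mu)^*\omega$, a nef and big class on $X'$. The operator $g^*:=\mu_*(g\mu)^*$ acts on the $(1,1)$-classes and the positive closed $(1,1)$-currents of $X$ itself. The numbers $\deg_pg:=\omega_g^p\cdot\omega^{n-p}$ satisfy $1\le\deg_pg\le(\deg g)^p$ and $\deg_pg^{-1}=\deg_{n-p}g$. The regularization theorem of Dinh and Sibony \cite{DS} gives a constant $C\ge1$ such that
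\begin{equation}\label{DSineq}
\omega_g^p\cdot\omega_h^q\cdot\omega^{n-p-q}\le C\deg_pg\,\deg_qh .
\end{equation}
In particular $\deg_p(gh)\le C\deg_pg\,\deg_ph$.

For matrices, the following formula is due to Berger and Wang \cite{BW}. Our proof combines periodic approximation, as in \cite{Kal}, with a non-autonomous version of a recursive inequality of Xie \cite{Xie}.

\begin{theorem}\label{BW}
For every non-empty finite set $S\subset\Bim(X)$,
$$\rho(S):=\lim_{k\to\infty}\max_{g\in S^k}(\deg g)^{1/k}=\sup_{k\ge1}\max_{g\in S^k}d_1(g)^{1/k}.$$
\end{theorem}

\begin{proof}
The inequality $\ge$ is clear, so assume $\rho(S)>1$. Let $\sigma$ be the shift of $S^\bZ$. For $s=(s_i)\in S^\bZ$, define $g_i$ by $g_0=\id$ and $g_{i+1}=s_ig_i$. The functions $a_p(i,j):=\log(C\deg_p(g_jg_i^{-1}))$, $i<j$, are continuous and form a subadditive process.

Given an ergodic measure, Kingman's theorems \cite{Ki} say that $a_p(0,k)/k$ and $a_p(-k,0)/k$ converge almost everywhere to a constant $\ell_p$, and that $a_p(i,j)\ge\sum_{i\le t<j}\phi_p\circ\sigma^t$ for some integrable $\phi_p$ of mean $\ell_p$. Subadditivity and Birkhoff's theorem then give, almost everywhere,
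$$a_p(-l,k)=\ell_p(k+l)+o(k+l)\qquad(k,l\to+\infty).$$
By the subadditive variational principle \cite[Appendix A]{Mo}, we can choose the measure so that $\ell_1=\log\rho(S)$. Fix $0<\chi<\ell_1$ such that the numbers $m_q:=\ell_q-q\chi$, $0\le q\le n$, are distinct, and let $m_p$ be the largest. It suffices to find $J$ and $w\in S^J$ with $d_1(w)\ge e^{\chi J}$.

Put $\beta_i:=e^{-\chi i}\omega_{g_i}$. For almost every $s$ and for $0\le q<n$ we have, using \eqref{DSineq} in the second line,
\begin{align*}
\log(\beta_k^p\cdot\beta_{-l}^{n-p})&=n\chi l+m_pk+m_pl+o(k+l),\\
\log(\beta_k^q\cdot\beta_{-l}^{n-1-q}\cdot\beta_0)&\le n\chi l+m_qk+m_{q+1}l+o(k+l).
\end{align*}
At least one of $m_q,m_{q+1}$ is smaller than $m_p$. So the ratio of $\beta_0\cdot(\beta_k+\beta_{-l})^{n-1}$ to $(\beta_k+\beta_{-l})^n$ tends to $0$ when $k,l\to\infty$ with $1/10\le k/l\le10$. By \eqref{Siu}, and since $\chi<\ell_1$, there are $k_0$ and a set $A\subset S^\bZ$ of positive measure on which
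\begin{equation}\label{three}
2\beta_0\le\beta_k+\beta_{-l}\quad\text{and}\quad\beta_k\cdot\omega^{n-1}\ge1
\end{equation}
for all such $k,l\ge k_0$. These inequalities depend only on the words $s_{-l}\dots s_{-1}$ and $s_0\dots s_{k-1}$.

Let $I(s):=\{t\in\bZ:\sigma^ts\in A\}$. By Birkhoff's theorem, for almost every $s$ there is an integer $K\ge k_0$ such that $I(s)$ meets $[t,1.1t]$ and $[-1.1t,-t]$ for all real $t\ge K$. Choose $A'\subset A$ of positive measure on which we can take the same $K$, the same $t_1\in I(s)\cap[K,1.1K]$, and the same word $s_0\dots s_{t_1-1}$. By recurrence there are $s\in A'$ and $J\ge12K$ with $\sigma^Js\in A'$.

Write $J=2^{h+1}K'$ with $h\ge1$ an integer and $3K\le K'<6K$. Move each of the points $2^iK'$ $(0\le i\le h)$ and $J-2^iK'$ $(0\le i<h)$ to a point of $I(s)$, by at most a tenth of its distance to $\{0,J\}$. Adding $0,t_1,J,J+t_1$, we get a subdivision
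$$0=t_0<t_1<\dots<t_r=J<t_{r+1}=J+t_1.$$
Its intervals have length at least $K$, and the ratio of two consecutive lengths lies in $[1/10,10]$. The points $t_1,\dots,t_r$ lie in $I(s)$. The first and last intervals carry the same word.

Now replace $s$ by the periodic sequence with period $s_0\dots s_{J-1}$, and extend the subdivision periodically. Pulling \eqref{three} back by $g_{t_j}$ gives $2\beta_{t_j}\le\beta_{t_{j+1}}+\beta_{t_{j-1}}$ for all $j\ge1$. So the sequence $b_j:=\beta_{t_j}\cdot\omega^{n-1}$ is convex, with $b_1\ge b_0=1$. Hence $b_j\ge1$ for all $j\ge0$. For $w:=g_J$ this gives $\deg w^i\ge e^{\chi Ji}$ for all $i\ge1$.
\end{proof}

From now on, a finitely generated group comes with a finite symmetric generating set, and $|g|$ denotes the word length. The next proof imitates the construction of John's ellipsoid.

\begin{corollary}\label{John}
Let $\Gamma\le\Bim(X)$ be finitely generated and of null entropy. For every $M\ge1$, some model $X_1$ carries a nef and big class $\alpha$ such that $h^*\alpha\le2n\alpha$ on $X_1$ for all $|h|\le M$.
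\end{corollary}

\begin{proof}
Put $\beta_g:=2^{-|g|/M}\omega_g$. By Theorem \ref{BW} and \eqref{Siu}, there is $r$ such that $\beta_g\le\omega$ for $|g|>r$. Choose $X_1$ carrying all the $\beta_g$ with $|g|\le r$, and let $\alpha$ maximize $\alpha^n$ on their convex hull. Differentiating towards $\beta_g$ gives $\beta_g\cdot\alpha^{n-1}\le\alpha^n$, so $\beta_g\le n\alpha$ by \eqref{Siu}. Since $\omega=\beta_{\id}$, this holds for all $g\in\Gamma$. The pull-back of $\alpha$ by $h$ to a higher model is a convex combination of the classes $2^{-|g|/M}\omega_{gh}\le2\beta_{gh}\le2n\alpha$. Push this inequality down to $X_1$.
\end{proof}

For a meromorphic map $\phi:X\dashrightarrow Y$, where $Y$ is compact with a K\"ahler class $\omega_Y$ of volume one, put $\deg\phi:=\phi^*\omega_Y\cdot\omega^{n-1}$.

\begin{lemma}\label{degrees}
Fix $\phi$. The following hold up to multiplicative constants.
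\begin{itemize}
\item[(1)] $\deg(\phi g)\lesssim\deg g$ for $g\in\Bim(X)$. If $\phi$ is generically finite onto its image, then $\deg(\phi g)\asymp\deg g$.
\item[(2)] If $\phi$ is dominant and $\dim Y>0$, then $\deg(h\phi)\asymp\deg h$ for $h\in\Bim(Y)$.
\end{itemize}
\end{lemma}

\begin{proof}
On a model where $\phi$ is holomorphic, $\omega$ is big, so $\phi^*\omega_Y\lesssim\omega$. If $\phi$ is generically finite, $\phi^*\omega_Y$ is big too. This gives (1). In (2), the upper bound follows from \eqref{Siu} on $Y$. For the lower bound, put $d=\dim Y$. All classes involved being nef,
$$\deg(h\phi)\gtrsim\phi^*\big((\omega_Y)_h\cdot\omega_Y^{d-1}\big)\cdot\omega^{n-d},$$
and the right side is a fixed positive multiple of $\deg h$.
\end{proof}

In particular, null entropy and boundedness pass to the base of an equivariant fibration.

\section{Seshadri constants along orbits}\label{s3}

In this section $Y$ is a compact K\"ahler manifold of dimension $d\ge2$ with a K\"ahler class $\theta$. From here on, a \emph{current} is a positive closed $(1,1)$-current. Its Lelong number at $y$ is $\nu(R,y)$, and $\nu(R,V)$ is the minimum of these numbers over an irreducible subvariety $V$. The sets $\{\nu(R,\cdot)\ge t\}$ are analytic, by Siu's theorem. \emph{Very general} means outside a countable union of proper analytic subsets. We use two results of Demailly.

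\begin{itemize}
\item[(D1)] \cite{De92} Given a current $R$ and $\delta>0$, there is a current $R'$ in the class $\{R\}+\delta\theta$ with $\nu(R,\cdot)-\delta\le\nu(R',\cdot)\le\nu(R,\cdot)$ and with \emph{analytic singularities} $\mathfrak a^\lambda$. This means that its local potentials are $\lambda\log\sum|h_i|+O(1)$, where $\lambda>0$ is rational and the $h_i$ generate a coherent ideal $\mathfrak a$.
\item[(D2)] \cite[\S6]{De93} Given $k$ points and $T>0$ with $kT^d<\theta^d$, some current in $\theta$ has Lelong number at least $T$ at each of them.
\end{itemize}

Let $\sigma$ be the blow-up of a finite set $\Sigma\subset Y$, with exceptional divisor $E$. The \emph{Seshadri constant} $\eps(\theta,\Sigma)$ is the largest $t$ such that $\sigma^*\theta-tE$ is nef. By the Demailly--P\u aun criterion \cite{DP},
\begin{equation}\label{Ses}
\eps(\theta,\Sigma)=\min_V\Big(\frac{\theta^{\dim V}\cdot V}{\sum_{y\in\Sigma}\mult_yV}\Big)^{1/\dim V},
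\end{equation}
where $V$ runs over the irreducible subvarieties of positive dimension meeting $\Sigma$. If $t<\eps(\theta,\Sigma)$, there is a $\theta$-psh function which is locally bounded off $\Sigma$ and equals $t\log\operatorname{dist}(\cdot,\Sigma)+O(1)$ near $\Sigma$. Conversely, such a function forces $t\le\eps(\theta,\Sigma)$.

Let $\Gamma\le\Bim(Y)$ be finitely generated and let $F\subset\Gamma$ be finite and non-empty. We will see that $\eps(\theta,Fy)$ takes a constant value $\eps_F$ for very general $y$. Write $\eps_1$ for this value when $F=\{\id\}$. Put
$$Q:=\{hf_1f_2^{-1}h^{-1}:f_1,f_2\in F,\ |h|\le d\}.$$

\begin{proposition}\label{zero}
Assume that $(gh)^*\theta\le\Lambda\theta$ for all $g\in Q^d$ and $|h|\le d$. Then there is a $\Gamma$-equivariant fibration $\psi:Y\dashrightarrow B$ with $\dim B<d$ such that:
\begin{itemize}
\item[(1)] if $\eps_F<\eps_1$, then $\psi\circ f_1f_2^{-1}=\psi$ for two distinct elements $f_1,f_2\in F$;
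\item[(2)] if $B$ is a point and $y$ is very general, then every current $R$ in $\theta$ satisfies
$$\min_{g\in Q^d}\nu(R,gy)<(d+1)\Lambda\eps_F.$$
\end{itemize}
\end{proposition}

The proof adapts to currents the differentiation argument of \cite{EKL}, the fibrations by Seshadri-exceptional subvarieties of \cite{HK}, and the chains of multiplicity loci used in zero estimates \cite{Ph}.

We first put the subvarieties of \eqref{Ses} in families. Fix a dense Zariski open set $U\subset Y$ on which the maps $f\in F$ and the maps $h$ with $|h|\le d$ are open embeddings, and on which the points $fy$, $f\in F$, are distinct. Consider the pairs $(y,V)$, where $y\in U$ and $V$ is an irreducible subvariety of positive dimension meeting $Fy$. The cycle space $\mathcal C(Y)$ has countably many irreducible components, all compact. By resolution of singularities, generic smoothness and induction on the dimension of the parameter space, the set of pairs is a countable union of connected manifolds $P$, each Zariski open in a compact analytic subset of $Y\times\mathcal C(Y)$, with the following properties. We write $s=(y_s,V_s)$ for the points of $P$.

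\begin{itemize}
\item[(a)] There are a smooth proper family $\cV\to P$ and a holomorphic map $e:\cV\to Y$ which restricts to a projective resolution $\cV_s\to V_s$ on each fibre.
\item[(b)] The set $\{f\in F:fy_s\in V_s\}$ is independent of $s$. The ideal of the submanifold $\{(s,fy_s):s\in P,\ f\in F\}$ of $P\times Y$ generates on $\cV$ the ideal of a divisor $D$ containing no fibre.
\item[(c)] Either the points $y_s$ lie in a proper analytic subset of $Y$, or $P$ is \emph{dominant}: the map $s\mapsto y_s$ is a submersion, and $e$ is a submersion at the general point of every fibre.
\end{itemize}

The ratio in \eqref{Ses} for $V_s$ and $Fy_s$ is given by intersection numbers of $e^*\theta$ and $D$ on $\cV_s$, so it is constant on $P$. A very general $y$ is of the form $y_s$ exactly for the dominant families. This proves that $\eps_F$ is well defined.

Fix a dominant $P$ whose ratio is $\eps_F$, and $f_0\in F$ with $f_0y_s\in V_s$. Replace $y_s$ by $f_0y_s$ and $F$ by $Ff_0^{-1}$, and shrink $P$ so that $y_s\in U$. This changes none of $\eps_F$, $FF^{-1}$ and $Q$. Now $y_s\in V_s$, and $hFh^{-1}\subset Q$ for $|h|\le d$.

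Fix a current in each pseudo-effective class of the form $\Lambda\theta-g^*\theta$, $g\in\Gamma$. Let $Y^\circ\subset U$ be a $\Gamma$-invariant set, with complement a countable union of proper analytic subsets, such that at each $y\in Y^\circ$ these currents have zero Lelong number, all elements of $\Gamma$ are local isomorphisms, the Seshadri constants at $Fy$ and $y$ are $\eps_F$ and $\eps_1$, and $y=y_s$ for some $s\in P$.

\begin{lemma}\label{diff}
If $y_s\in Y^\circ$ and $R$ is a current in $\theta$, then
$$\nu(R,V_s)\ge\min_{f\in F}\nu(R,fy_s)-\eps_F.$$
\end{lemma}

\begin{proof}
By (D1), rescaling and passing to the limit, we may assume that $R$ has analytic singularities $\mathfrak a^\lambda$. Let $a$ be the order of $\mathfrak a$ at a general point of $V_s$, and $b$ its least order at a point of $Fy_s$. We must show that $\lambda(b-a)\le\eps_F$, so assume $b>a$.

Restrict $\cV$ to a small disc through $s$ in a general direction, with coordinate $u$ centred at $s$. By (c), the pull-back of $\mathfrak a$ is $u^a\mathfrak b$, where $\mathfrak b$ does not vanish identically on $\cV_s$. Let $v$ be a local equation of $D$. The marked points move by $O(u)$ along the disc, so the ideal of the fixed set $Fy_s$ pulls back into $(u,v)$. Thus $u^a\mathfrak b\subset(u,v)^b$. Since $u,v$ is a regular sequence at their common zeros, $\mathfrak b\subset(u,v)^{b-a}$.

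Therefore the restriction of $e^*R-\lambda a[\cV_s]$ to $\cV_s$ is defined and dominates $\lambda(b-a)[D|_{\cV_s}]$. So $e^*\theta-\lambda(b-a)D$ is pseudo-effective on $\cV_s$. On $\cV_s$ the class $e^*\theta$ is big, while $e^*\theta-\eps_FD$ is nef with top power zero, hence not big. This forces $\lambda(b-a)\le\eps_F$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{zero}}]
For $0\le j\le d$, call an analytic set $Z\subset Y$ \emph{$j$-stable} if
$$hy_s\in Z\ \Longrightarrow\ h(V_s\cap U)\subset Z\qquad(s\in P,\ |h|\le j).$$
The conclusion is a closed condition on $s$, and $s\mapsto hy_s$ is open. So it is enough to test the implication when $hy_s$ lies in a dense subset of $Z$. It follows that the irreducible components of a $j$-stable set are $j$-stable. Intersections of $j$-stable sets are $j$-stable as well. By the Chevalley--Remmert theorem, the irreducible $j$-stable subvarieties form a constructible subset of each component of $\mathcal C(Y)$. They thus fall into countably many irreducible families.

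Let $r_j$ be the least dimension of the members of such a family dominating $Y$. It exists because $Y$ is $j$-stable. A very general point $y$ lies on a member $Z_j(y)$ of this family, and on no $j$-stable subvariety of smaller dimension. Taking intersections, we see that $Z_j(y)$ is the smallest $j$-stable set containing $y$. In particular it is unique, so the $Z_j(y)$ are the very general fibres of a fibration $\psi_j$. Its base has a K\"ahler model by \cite{Va}.

We have $1\le r_0\le\dots\le r_d\le d$. Hence $r_j=r_{j+1}$ for some $j<d$, and then $Z_j(y)=Z_{j+1}(y)$. If $g$ is a generator, the strict transform $g^{-1}(Z_{j+1}(gy))$ is $j$-stable. It contains $y$ and has dimension $r_j$, so it equals $Z_j(y)$. Thus $\psi:=\psi_j$ is $\Gamma$-equivariant.

If $\eps_F<\eps_1$, then by \eqref{Ses} and (b) there is $f\in F\setminus\{\id\}$ with $fy_s\in V_s$ for all $s$. So $fy\in Z_j(y)$ for very general $y$. This proves (1).

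For (2), suppose that the inequality fails at some $y\in Y^\circ$. For $1\le i\le d+1$, consider the analytic set
$$L_i:=\{z\in Y:\nu(g^*R,z)\ge i\Lambda\eps_F\ \text{ for all }g\in Q^{i-1}\}.$$
Since $\id\in Q$, we have $Y\ne L_1\supset\dots\supset L_{d+1}\ni y$. Comparing dimensions at $y$, we find $i$ such that $L_i$ and $L_{i+1}$ have a common irreducible component $Z\ni y$.

We claim that $Z$ is $d$-stable. Let $z=hy_s$ be a point of $Z\cap Y^\circ$ lying on no other component of $L_i$. For $g\in Q^{i-1}$ and $f\in F$,
$$\nu\big((gh)^*R,fy_s\big)=\nu(R,ghfh^{-1}z)\ge(i+1)\Lambda\eps_F.$$
Add to $(gh)^*R$ the fixed current in $\Lambda\theta-(gh)^*\theta$, which has zero Lelong number along $V_s$, and divide by $\Lambda$. Lemma \ref{diff} then gives $\nu((gh)^*R,V_s)\ge i\Lambda\eps_F$. Hence $h(V_s\cap U)\subset L_i$. This set is irreducible and contains $z$, so it lies in $Z$. The claim follows. If $y$ is very general, we get $Z_j(y)\subset Z\ne Y$, and $B$ is not a point.
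\end{proof}

\section{Almost invariant K\"ahler classes}\label{s4}

In this section $n\ge2$, and $\Gamma\le\Bim(X)$ is finitely generated, primitive and of null entropy. We use Boucksom's volume of $(1,1)$-classes \cite{Bo02}. It is continuous and increasing for $\le$, equals the top power on nef classes, and does not decrease under push-forward from a model.

\begin{proposition}\label{good}
There are constants $\Lambda\ge1$, $0<c<1$ and $C_0$, depending only on $X$, with the following property. For every $M\ge n$, some model $X'$ carries a K\"ahler class $\theta$ with $\theta^n=1$ and a pseudo-effective class $\kappa$ such that:
\begin{itemize}
\item[(1)] $g^*\theta\le\Lambda\theta$ on $X'$ for $|g|\le M$;
\item[(2)] $\eps(\theta,x)>c$ for very general $x$;
\item[(3)] $\vol(\kappa+(\Lambda+3)\theta)\le C_0$;
\item[(4)] if $\sigma:\widehat X\to X'$ is the blow-up of a finite set, with exceptional divisor $E$, then $c_1(\cG)\le\sigma^*\kappa+(n-1)E$ for every coherent subsheaf $\cG\subset\Omega^1_{\widehat X}$.
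\end{itemize}
\end{proposition}

A class is \emph{modified nef} if it is a limit of push-forwards of K\"ahler classes from models. Every pseudo-effective class is the sum of a modified nef class and of an effective $\bR$-divisor, its \emph{negative part}, which is contained in all its currents \cite{Bo04}.

\begin{lemma}\label{mov}
If $\gamma$ is modified nef and $\theta$ is K\"ahler, then $\gamma\le\dfrac{\vol(\gamma+\theta)}{\theta^n}\,\theta$.
\end{lemma}

\begin{proof}
By continuity, assume that $\gamma$ is the push-forward of a K\"ahler class $\zeta$. Then $n\,\zeta\cdot\theta^{n-1}\le(\zeta+\theta)^n\le\vol(\gamma+\theta)$. Apply \eqref{Siu} and push forward.
\end{proof}

We also need the following known results.

\begin{theorem}\label{known}
Let $W$ be a compact K\"ahler manifold and $\cG\subset\Omega^1_W$ a coherent subsheaf.
\begin{itemize}
\item[(1)] If $K_W$ is not pseudo-effective, then $W$ is uniruled \cite{BDPP}, \cite[Theorem 1.1]{Ou}.
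\item[(2)] If $K_W$ is pseudo-effective, then $c_1(\cG)\le K_W$ \cite{CP}, \cite[Theorem 1.4]{CaoP}.
\item[(3)] If $W$ is projective, $\alpha$ is a nef $\bR$-divisor class and $K_W+\alpha\ge0$, then $c_1(\cG)\le K_W+\alpha$ \cite[Theorem 1.3]{CP}.
\end{itemize}
\end{theorem}

The theorem cited in (3) concerns a log smooth pair $(W,D)$ with $K_W+D\ge0$. It says that, on an adapted cover, the quotients of the orbifold cotangent bundle have non-negative degree on the movable classes of $W$. This bundle contains the pull-back of $\Omega_W^1$, and its determinant is the pull-back of $K_W+D$. So $c_1(\cG)\le K_W+D$ by the duality of \cite{BDPP}. To get (3), take for $D$ a small rational multiple of a smooth very ample divisor, with $D-\alpha$ ample and tending to $0$.

\begin{proof}[{\bf Proof of Proposition \ref{good}}]
Take $X_1$ and $\alpha$ from Corollary \ref{John}. Write $K=K_{X_1}$, and let $\tau$ be the least $t\ge0$ with $K+t\alpha\ge0$. If $\tau>0$, put $t=2\tau$. If $\tau=0$, take $t>0$ so small that $\vol(K+t\alpha)\le\vol(K_X)+1$. In both cases $\beta:=K+t\alpha\ge t\alpha/2$ is big. Let $v$ be its volume. The ramification formula gives $g^*K\le K$, so
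$$g^*\beta\le K+2nt\alpha\le(4n-1)\beta\qquad(|g|\le M).$$

By Fujita approximation \cite{Bo02}, there are a model $\mu:X'\to X_1$ and a K\"ahler class $\theta_0\le\mu^*\beta$ with $\theta_0^n\ge v/2$. The class $g^*\theta_0$ is modified nef, and $\mu_*(g^*\theta_0+\theta_0)\le4n\beta$. By Lemma \ref{mov}, $g^*\theta_0\le\Lambda\theta_0$ with $\Lambda:=2(4n)^n$. So (1) holds for $\theta:=\theta_0/(\theta_0^n)^{1/n}$.

Apply Proposition \ref{zero} on $X'$ with $F=\{\id\}$. As $\Gamma$ is primitive, $B$ is a point. By (D2) with $T=1/2$, we get (2) with $c:=1/(2(n+1)\Lambda)$.

We next bound $v$. Only the case $\tau>0$ needs an argument. Then $X$ is uniruled. Its maximal rationally connected fibration is equivariant, so $X$ is rationally connected. Hence its models are projective and all their real $(1,1)$-classes are $\bR$-divisor classes. The class $K+\beta/2=\frac32(K+\frac23\tau\alpha)$ is not pseudo-effective, so neither is $K_{X'}+\theta_0/2$. By \cite{BDPP}, the latter is negative on a covering family of irreducible curves $Z$. By bend and break \cite{MM}, a general point lies on a rational curve of $\theta_0$-degree at most
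$$2n\,\frac{\theta_0\cdot Z}{-K_{X'}\cdot Z}\le4n.$$
Together with (2), this gives $c\,(v/2)^{1/n}\le4n$.

Put $\kappa:=K_{X'}+t\mu^*\alpha$. It is pseudo-effective and $\mu_*\kappa=\beta$. Since $\mu_*\theta\le2v^{-1/n}\beta$,
$$\vol(\kappa+(\Lambda+3)\theta)\le\big(v^{1/n}+2(\Lambda+3)\big)^n.$$
This proves (3). Finally $\sigma^*\kappa+(n-1)E=K_{\widehat X}+t(\mu\sigma)^*\alpha$. So (4) follows from Theorem \ref{known}(2) if $\tau=0$, and from Theorem \ref{known}(3) if $\tau>0$.
\end{proof}

Below, $\pi:\bP(\cE)\to W$ is the bundle of hyperplanes of a vector bundle $\cE$, and $\xi=c_1(\cO(1))$.

\begin{lemma}\label{Finsler}
Let $W$ be a compact K\"ahler manifold. Let $\eta\ge0$ be a class such that $c_1(\cG)\le\eta$ for all coherent $\cG\subset\cE$. If $a\ge0$ and $\pi^*\gamma+a\xi\ge0$, then $\gamma+a\eta\ge0$.
\end{lemma}

\begin{proof}
By Lamari's criterion \cite[Lemme 3.3]{La}, it suffices to show that $\gamma+a\eta$ has non-negative degree for every Gauduchon metric of volume one. Fix such a metric, and represent $\gamma$ by a form whose trace is the constant $\deg\gamma$. All subsheaves of $\cE$ have slope at most $\deg\eta$. By \cite[Theorem 1.5]{LZZ}, for every $\delta>0$ there is then a Hermitian metric on $\cE$ whose mean curvature is at most $2\pi(\deg\eta+\delta)\id$.

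These choices give a smooth form $\Phi$ representing $\pi^*\gamma+a\xi$. A $\Phi$-psh function exists and attains its maximum. At a maximum point $\Phi$ is semi-positive, since otherwise the function would be strictly subharmonic on a small disc through that point. The trace of $\Phi$ on the horizontal space there is at most $\deg\gamma+a(\deg\eta+\delta)$. So this number is non-negative. Let $\delta\to0$.
\end{proof}

For the rest of the section, fix $M\ge n$ and write $X$ for the model $X'$ of Proposition \ref{good}. \emph{All constants will be independent of $M$.} Let $k=l^n$ with $l\ge1$ an integer. We call distinct points $x_1,\dots,x_k$ \emph{admissible} if they avoid the negative part of $\kappa+(\Lambda+2)\theta$ and satisfy
$$\eps(\theta,x_a)>c\quad(1\le a\le k),\qquad\eps(\theta,\{x_1,\dots,x_k\})>\frac{c}{3l}.$$

\begin{lemma}\label{adm}
Very general points of some non-empty open subset of $X^k$ are admissible.
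\end{lemma}

\begin{proof}
We split one pole into $k$ poles, in the spirit of \cite{Bi}. Take a coordinate ball centred at a very general point, and a local potential $\rho$ of the K\"ahler form there. Let $\varphi$ be $\theta$-psh with the single pole $c\log\|z\|+O(1)$, and put
$$v_\delta:=\frac{c}{2l}\log\|(z_1^l-\delta^l,\dots,z_n^l-\delta^l)\|-\rho-A.$$
Choose $A$ large and then $r$ small, so that $v_0<\varphi-1$ near $\|z\|=1$ and $v_0>\varphi+1$ near $\|z\|=r$. For small $\delta>0$, glue $v_\delta$ on $\|z\|\le r$, $\max(v_\delta,\varphi)$ on $r\le\|z\|\le1$, and $\varphi$ elsewhere. The resulting function shows that the Seshadri constant at the $k$ poles of $v_\delta$ is at least $c/(2l)$. The K\"ahler condition is open in the family of blow-ups, so the constant exceeds $c/(3l)$ for all nearby configurations.
\end{proof}

Let $\Delta\subset X\times X$ be the diagonal.

\begin{lemma}\label{prop}
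There is a constant $C_1$ with the following property. Let $x_1,\dots,x_k$ be admissible, with $k=l^n$, and let $C_1/l\le T\le1$. Let $y$ be a point of a compact K\"ahler manifold $Y$, possibly of dimension $0$. Let $R$ be a current on $X\times X\times Y$ whose class restricts on $\Delta\times\{y\}\cong X$ to a class $\le(\Lambda+1)\theta$. If $\nu(R,(x_j,x_j,y))\ge T$ for all $j$, then
$$\nu(R,\Delta\times\{y\})\ge T/(2n).$$
\end{lemma}

\begin{proof}
Suppose not. By (D1) we get a current with analytic singularities $\mathfrak a^\lambda$ and restricted class $\le(\Lambda+2)\theta$, such that
$$\lambda a<T/(2n),\qquad\lambda b\ge3T/4.$$
Here $a$ is the generic order of $\mathfrak a$ along $\Delta\times\{y\}$, and $b$ is its least order at the points $(x_j,x_j,y)$.

Blow up $\Delta\times\{y\}$, whose conormal bundle is $\cE=\Omega^1_X\oplus\cO^{\dim Y}$. Subtract $\lambda a$ times the exceptional divisor $\bP(\cE)$ from the pulled-back current, and restrict to $\bP(\cE)$. The singularities of the restriction are given by the normal Taylor terms of degree $a$ of the sections of $\mathfrak a$. The coefficients of these terms vanish to order at least $b-a$ at each $x_j$. So, if $\sigma:\widehat X\to X$ blows up the $x_j$, the class
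$$\pi^*\big((\Lambda+2)\sigma^*\theta-\lambda(b-a)E\big)+\lambda a\,\xi$$
is pseudo-effective on $\bP(\sigma^*\cE)$.

We have $\sigma^*\cE\subset\Omega^1_{\widehat X}\oplus\cO^{\dim Y}$, and subsheaves of a trivial bundle have $c_1\le0$. By Proposition \ref{good}(4), Lemma \ref{Finsler} applies with $\eta=\sigma^*\kappa+(n-1)E$. Since $\lambda a\le1$ and $\lambda b-n\lambda a\ge T/4$, it gives
$$\sigma^*\big(\kappa+(\Lambda+2)\theta\big)-\tfrac T4E\ge0.$$
Thus $\kappa+(\Lambda+2)\theta$ contains a current with Lelong numbers at least $T/4$ at the $x_j$. Removing the negative part does not change these numbers. The remaining class is $\le C_0\theta$, by Lemma \ref{mov} and Proposition \ref{good}(3). Hence
$$0\le\big(C_0\sigma^*\theta-\tfrac T4E\big)\cdot\big(\sigma^*\theta-\tfrac c{3l}E\big)^{n-1}=C_0-\tfrac{Tl}4\big(\tfrac c3\big)^{n-1}.$$
This is impossible if we take $C_1:=5C_0(3/c)^{n-1}$.
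\end{proof}

Write $\theta^{[j]}$ for the sum of the pull-backs of $\theta$ to $X^j$.

\begin{proposition}\label{aux}
There are $k=l^n$ and $T_0>0$, independent of $M$, with the following property. For all admissible $x_1,\dots,x_k$, some current $R$ in $\theta^{[k+2]}$ satisfies
$$\nu\big(R,(z,gz,gx_1,\dots,gx_k)\big)\ge T_0$$
whenever $|g|\le M$ and $g$ is a local isomorphism at $z,x_1,\dots,x_k$.
\end{proposition}

\begin{proof}
First fix an integer $l_0\ge\max(1,C_1^2)$ and $l_0^n$ admissible points. By (D2), some current in $\theta^{[2]}$ has Lelong numbers at least $l_0^{-1/2}$ at the corresponding points of $\Delta$. By Lemma \ref{prop}, its Lelong number along $\Delta$ is at least $l_0^{-1/2}/(2n)$. By (D1) and rescaling, there is a $\theta^{[2]}$-psh function $\Psi$ with analytic singularities and Lelong number at least $c_1$ along $\Delta$. Here $0<c_1\le c$ is a rational constant.

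Now let $x_1,\dots,x_k$ be admissible, with $k$ to be chosen. Let $\varphi_a$ be $\theta$-psh with a single logarithmic pole of weight $c_1$ at $x_a$. The function
$$u_a(z,w,y_a):=\max\big(\varphi_a(z),\Psi(w,y_a)\big)$$
is $\theta^{[3]}$-psh, with Lelong number at least $c_1$ along $\{x_a\}\times\Delta$. It has analytic singularities, along a set of codimension at least $n+1$.

For a function $u$ which is psh with respect to a K\"ahler form, let $m(u)\in[0,1]$ be its non-pluripolar Monge--Amp\`ere mass divided by the total volume. Let $D$ be the divisor of poles of $u_a$ on a log resolution. For $0\le t\le1$,
$$m(tu_a)=(\theta^{[3]}-tD)^{3n}/(\theta^{[3]})^{3n}.$$
This polynomial has degree at most $3n$ and takes values in $[0,1]$ on $[0,1]$. So its coefficients are bounded in terms of $n$. The coefficients of $t,\dots,t^n$ vanish because of the codimension of the image of $D$. Hence $m(tu_a)\ge1-C_2t^{n+1}$, where $C_2\ge1$ depends only on $n$. The value $m(tu_a)$ is unchanged when $u_a$ is viewed as a function of $(z,w,y_1,\dots,y_k)\in X^{k+2}$.

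By Darvas, Di Nezza and Lu \cite[Lemma 5.1 and Theorem 5.4]{DDL}, if $m(u)+m(u')>1$, there is a function $u''\le\min(u,u')$, psh for the same form, with $m(u'')\ge m(u)+m(u')-1$. Take $t:=(2C_2k)^{-1/(n+1)}$ and apply this $k-1$ times. We get a $\theta^{[k+2]}$-psh function lying below all the $tu_a$. Its current $R$ has Lelong number at least $T:=c_1t$ along each of the sets $\{z=x_a,\ w=y_a\}$.

As $T$ is a constant multiple of $l^{-n/(n+1)}$, we can fix $l$ so that $T\ge C_1/l$. Let $g$ be as in the statement, and put $y=(gx_1,\dots,gx_k)$. The pull-back of $R$ by $\id\times g\times\id$ has Lelong number at least $T$ at each point $(x_a,x_a,y)$. Its class restricts on $\Delta\times\{y\}$ to $\theta+g^*\theta\le(\Lambda+1)\theta$. Lemma \ref{prop} gives the result with $T_0:=T/(2n)$.
\end{proof}

\section{General form of Theorem \ref{ThA} and proofs of the main results}\label{s5}

Theorems \ref{ThA} and \ref{ThB} will be deduced from the next statement, which extends \cite[Theorem 4.1(1)]{DHZ}.

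\begin{theorem}\label{ThD}
Let $G\le\Bim(X)$ be primitive and let $N$ be a normal subgroup of null entropy.
\begin{itemize}
\item[(1)] Every finitely generated subgroup of $N$ is bounded.
\item[(2)] If $N\le\Aut(X)$, then $N\cap\Aut_0(X)$ has finite index in $N$.
\end{itemize}
\end{theorem}

We begin with a lemma in the spirit of Bell, Moosa and Satriano \cite{BMS}. Groups act diagonally on the powers of $X$.

\begin{lemma}\label{kernel}
Let $\Gamma\le\Bim(X)$ be countable and primitive. Let $\psi:X^{k+1}\dashrightarrow B$ be a $\Gamma$-equivariant fibration with $\dim B>0$. Then the kernel of $\Gamma\to\Bim(B)$ is bounded.
\end{lemma}

\begin{proof}
We may assume that $\psi$ depends on the first variable. For $y=(y_1,\dots,y_j)\in(X^k)^j$ put
$$\psi_y(x):=\big(\psi(x,y_1),\dots,\psi(x,y_j)\big).$$
Choose $j$ so that the rank $r\ge1$ of $d_x\psi_y$ at a general $(x,y)$ is maximal. Then $d_x\psi_{(y,y')}$ also has rank $r$, so $\ker d_x\psi_y=\ker d_x\psi_{y'}$ for general $(x,y,y')$. This distribution is therefore independent of the general point $y$. It is $\Gamma$-invariant because $\psi$ is equivariant. So the Stein factorization of $\psi_y$ is an equivariant fibration of $X$, and $r=n$ by primitivity.

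By generic smoothness, $\deg\psi_y$ is constant for $y$ in a dense Zariski open set. Fix a very general $y$. If $g$ acts trivially on $B$, then $\psi_y\circ g=\psi_{g^{-1}y}$ has this constant degree. Lemma \ref{degrees}(1) now bounds $\deg g$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThC}}]
Replace $X$ by the base of an equivariant fibration, of least positive dimension, and $\Gamma$ by its image. Then $\Gamma$ is primitive and of null entropy, and we must show that it is bounded. This is clear for $n=1$, so let $n\ge2$.

The product of two bounded normal subgroups is bounded, by \eqref{DSineq}. So the union $\Gamma_b$ of all bounded normal subgroups is a normal subgroup, and its finitely generated subgroups are bounded. If $\Gamma_b$ has finite index, it is finitely generated, and $\Gamma$ is bounded. Assume that the index is infinite.

Take the constants $\Lambda,c,k,T_0$ of Section \ref{s4}, and put $d:=n(k+1)$. Choose a finite set $F\subset\Gamma$ of elements distinct modulo $\Gamma_b$, so large that
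\begin{equation}\label{Fbig}
\Big(\frac{d!}{\#F}\Big)^{1/d}<\min\Big(c,\frac{T_0}{(d+1)\Lambda}\Big).
\end{equation}
Define $Q$ as in Section \ref{s3}. Choose $M\ge d+\max\{|g|:g\in Q^d\}$, and pass to the model given by Proposition \ref{good}. Then Proposition \ref{zero} applies to $X^{k+1}$, the class $\theta^{[k+1]}$ and $F$. Let $\psi:X^{k+1}\dashrightarrow B$ be the resulting fibration.

We have $(\theta^{[k+1]})^d\le d!$. So by \eqref{Ses}, $\eps_F$ is at most the left side of \eqref{Fbig}. On the other hand $\eps_1\ge c$: take the maximum of $k+1$ functions, one on each factor, each with a single logarithmic pole of weight $c$. By Proposition \ref{zero}(1), some element outside $\Gamma_b$ acts trivially on $B$. By Lemma \ref{kernel}, $B$ must be a point.

Choose very general admissible points $x_1,\dots,x_k$ by Lemma \ref{adm}, and let $R$ be the current of Proposition \ref{aux}. For almost every $z\in X$, the point $y=(z,x_1,\dots,x_k)$ is very general in $X^{k+1}$, and $R$ can be restricted to $\{z\}\times X^{k+1}$. Lelong numbers do not decrease under restriction. So we obtain a current in $\theta^{[k+1]}$ whose Lelong number at $gy$ is at least $T_0>(d+1)\Lambda\eps_F$ for all $g\in Q^d$. This contradicts Proposition \ref{zero}(2).
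\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThD}}]
We identify fibrations having the same general fibres. Let $\Gamma\le N$ be finitely generated. Call a $\Gamma$-equivariant fibration $\pi$ \emph{bounded} if $\deg(\pi g)$ is bounded for $g\in\Gamma$. By Lemma \ref{degrees}(2), this means that the action on the base is bounded.

If $\pi_1$ and $\pi_2$ are bounded, so is the Stein factorization of $(\pi_1,\pi_2)$. Indeed, the sum of the two K\"ahler classes pulls back to a big class on its base. Hence there is a bounded fibration $\pi_\Gamma$ through which all the others factor. Its base has dimension $b(\Gamma)\ge1$, by Theorem \ref{ThC}. If $\Gamma\le\Gamma'$, then $\pi_{\Gamma'}$ factors through $\pi_\Gamma$.

Choose $\Gamma$ with $b(\Gamma)$ minimal. Let $g\in G$, and let $\Gamma'\le N$ be generated by $\Gamma$ and $g^{-1}\Gamma g$. By minimality,
$$\pi_\Gamma=\pi_{\Gamma'}=\pi_{g^{-1}\Gamma g}=\pi_\Gamma\circ g.$$
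So $\pi_\Gamma$ is $G$-equivariant, and $b(\Gamma)=n$. Since this was the minimal value, (1) follows.

In case (2), the classes $(g^m)^*\omega$, $m\ge0$, are bounded for each $g\in N$. By the Fujiki--Lieberman type theorem \cite[Theorem 2.1]{DHZ}, a group with this property has a finite-index subgroup contained in $\Aut_0(X)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThA}}]
With Theorem \ref{ThD}(2) in hand, we can follow \cite{FZ,DHZ}. Assume that $N$ is infinite. Let $H$ be the identity component of the Zariski closure of $N\cap\Aut_0(X)$ in $\Aut_0(X)$. It is non-trivial and normalized by $G$. The meromorphic quotient $X\dashrightarrow X/H$ of \cite{Fu} is $G$-equivariant, so $H$ has a dense open orbit. The Albanese map is then a surjective fibre bundle with connected fibres. By primitivity, either it is an isomorphism, or $h^{1,0}(X)=0$.

In the second case $H$ is a linear algebraic group \cite{Fu} with a dense orbit. Then $\Aut(X)/\Aut_0(X)$ is finite by \cite[Theorem 1.2]{FZ}, which excludes positive entropy. So $X$ is a torus, and $\Aut_0(X)$ is its group of translations.
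\end{proof}

\begin{lemma}\label{nonproj}
Assume that $X$ is not projective, and that $\Bim(X)$ is primitive and has an infinite bounded subgroup. Then $X$ is bimeromorphic to a complex torus.
\end{lemma}

\begin{proof}
The algebraic reduction is equivariant, so $X$ has algebraic dimension $0$. Its Albanese map is therefore surjective with connected fibres \cite[\S13]{Ue}. If $h^{1,0}(X)>0$, this map is bimeromorphic by primitivity. Assume that $h^{1,0}(X)=0$.

The graphs of the elements of the bounded group have bounded volume. Their Zariski closure in $\mathcal C(X\times X)$ thus has a compact component of positive dimension. Resolving it, we get a compact manifold $Z$ and a meromorphic map $e:Z\times X\dashrightarrow X$ defining a non-constant family of maps, the general one being bimeromorphic. For a holomorphic $2$-form $\phi$ on $X$, the mixed K\"unneth component of $e^*\phi$ vanishes, since $h^{1,0}(X)=0$. So at a general point, $de(T_Z)$ lies in the kernel of $\phi$.

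Consequently all holomorphic $2$-forms of $X$ vanish on the subvarieties $e(Z\times\{x\})$, for general $x$. A rational class close to $\omega$ then pulls back to a rational big $(1,1)$-class on their resolutions. So they are Moishezon. They have positive dimension and they dominate $X$. By Campana \cite{Ca}, the largest irreducible Moishezon subvarieties through very general points are the fibres of a fibration. This fibration is equivariant, so its base is a point. Thus $X$ is Moishezon and K\"ahler, hence projective, a contradiction.
\end{proof}

When $X$ is projective, a bounded subgroup of $\Bim(X)$ is Zariski dense in an algebraic group acting faithfully and rationally on $X$. This action is regular on some birational model \cite{We,HZ}.

\begin{proof}[{\bf Proof of Theorem \ref{ThB}}]
Assume that $N$ has an infinite finitely generated subgroup. All such subgroups are bounded, by Theorem \ref{ThD}. Bimeromorphic self-maps of a torus are affine. So by Lemma \ref{nonproj} we may assume that $X$ is projective.

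Let $\mathcal H$ be the family of the identity components of the Zariski closures of these subgroups. It consists of non-trivial connected algebraic groups, it is directed by inclusion, and it is stable under conjugation by $G$. \emph{Any non-empty family with these three properties has a member with a dense orbit.} Indeed, the members whose general orbits have maximal dimension share the same Rosenlicht quotient, which is therefore $G$-equivariant.

As in the proof of Theorem \ref{ThA}, either $X$ is birational to an abelian variety and we are done, or $h^{1,0}(X)=0$ and all $H\in\mathcal H$ are linear. Consider the latter case. An algebraic torus acting faithfully on $X$ has dimension at most $n$. So the Levi subgroups of the $H$ have bounded dimension. Keep only those $H$ for which this dimension is maximal. If $H\le H'$, then $H$ maps onto the reductive quotient of $H'$. So the unipotent radicals satisfy $U_H\le U_{H'}$. Their derived lengths are bounded in terms of $n$ \cite{ET}. Let $j$ be the largest.

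Suppose $j\ge1$. The non-trivial derived subgroups $U_H^{(j-1)}$ are commutative and form a family as above. A commutative group acting faithfully acts freely on a dense orbit. So this family has a largest member, isomorphic to $\bC^n$, and $X$ is birational to it. The group $G$ normalizes the translations of $\bC^n$, hence consists of affine maps. This excludes positive entropy.

So $j=0$, and the family is reduced to one reductive group $H$, normalized by $G$, with a dense orbit $H/H_0$. If $H$ were semisimple, every element of $G$ would have a power in the product of $H$ and its centralizer in $\Bim(X)$. That centralizer is the algebraic group $N_H(H_0)/H_0$, so again $G$ would have null entropy. Hence the connected centre of $H$ is a non-trivial algebraic torus normalized by $G$. It has a dense orbit, so $X$ is birational to $(\bC^*)^n$. There $G$ normalizes the translations and thus acts by affine automorphisms.
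\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{Burnside}}]
We argue by induction on $n$. Let $\Gamma$ be a finitely generated torsion group. It has null entropy. Choose an equivariant fibration $X\dashrightarrow Y$ with $\dim Y>0$ minimal. The image $\Gamma_Y$ of $\Gamma$ is primitive, hence bounded by Theorem \ref{ThC}.

Suppose that $\Gamma_Y$ is infinite. Then it lies in an algebraic group or, by Lemma \ref{nonproj}, in the affine group of a torus. These groups are iterated extensions of finite, abelian and complex linear groups. By Schur's theorem, their finitely generated torsion subgroups are finite, a contradiction.

So the kernel of $\Gamma\to\Gamma_Y$ has finite index and is finitely generated. It acts faithfully on a K\"ahler model of a very general fibre, which has dimension less than $n$. It is therefore finite, and so is $\Gamma$.
\end{proof}

\end{document}
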